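\documentclass{amsart}
\usepackage{amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{situation}[equation]{}
\newtheorem{example}[equation]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Tr}{Tr}

\title[The Boyarsky principle]{Kummer twisted rigid cohomology and the Boyarsky principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Dwork's Boyarsky principle for rigid cohomology, in every degree and
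at every prime. We deduce a Gross--Koblitz formula for arbitrary exponential
sums, and a limit law for the slopes in Kummer towers.
\end{abstract}
\maketitle

\section*{Introduction}

\begin{situation}
\textbf{Frobenius as a function of a character.}
Let $k$ be a field with $q$ elements and characteristic $p$, and let $k_m$ be
its extension of degree $m$. Let $K$ be a finite extension of $\Q_p$ with
residue field $k$, containing a root $\pi$ of $\pi^{p-1}=-p$. We take $|p|=1/p$.
The characters of $(k_m^\times)^r$ are
\[
 \chi_a(x)=\prod_{i=1}^r[x_i]^{-(q^m-1)a_i},\qquad
 a\in\Xi_m=\{a\in[0,1)^r:(q^m-1)a\in\Z^r\},
\]
where $[x]$ is the Teichm\"uller lift. Let $a^{(j)}\in\Xi_m$ be the fractional
part of $q^ja$.

When $q=p$ and $r=1$, the formula of Gross and Koblitz \cite{GK} reads
\[
 -\sum_{x\in k_m^\times}\chi_a(x)\psi(\Tr x)
 =\gamma(a^{(0)})\gamma(a^{(1)})\cdots\gamma(a^{(m-1)}).
\]
Here $\psi$ is the additive character attached to $\pi$, and $\gamma$ is Morita's
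gamma function times a locally constant power of $\pi$. So one locally analytic
function on $\Z_p$ determines all Gauss sums. In \cite{Bo} this function is
obtained from the Frobenius on the cohomology of $x^a\mathrm{e}^{\pi x}$.
Dwork \cite{Dw1} proposed that the phenomenon is general: when a cohomology
space is parametrized rationally by a character, its Frobenius matrix should
depend $p$-adic analytically on the character, up to poles. This is the
\emph{Boyarsky principle}.
\end{situation}

We treat the principle for the following data.
\begin{itemize}
\item $X$ is a separated $k$-scheme of finite type, $g=(g_1,\dots,g_r)$ is a
tuple of units on $X$, and $E$ is an overconvergent $F$-isocrystal on $X/K$,
where $F$ is the $q$-power Frobenius. Exponential sums correspond to the
pullback $E=f^*\mathcal{L}_\pi$ of the Dwork isocrystal by a function $f$.
\item For $a\in\Z_{(p)}^r$, $\cK^a$ is the Kummer isocrystal, with connection
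$\mathrm{d}+\sum a_i\dlog g_i$, and
$\HH^i(a)=\HH^i_{\mathrm{rig}}(X/K,E\otimes\cK^a)$. There are Frobenius and
contiguity maps
\[
 F\colon \HH^i(a)\to\HH^i(qa),\qquad
 g^v\colon\HH^i(a+v)\to\HH^i(a)\quad(v\in\Z^r).
\]
For $a\in\Xi_m$, the $q^m$-Frobenius of $\HH^i(a)$ is $g^{(q^m-1)a}F^m$.
\item $\cA$ is the ring of locally analytic functions $\Z_p^r\to K$. Its total
ring of fractions $\mathcal{M}$ is the ring of \emph{meromorphic} functions.
\item A property holds for \emph{general} $a\in\Z_{(p)}^r$ if there are a
non-zero-divisor $\delta\in\cA$ and finitely many nonzero integral linear forms
$L$ such that it holds whenever $\delta(a)\ne0$ and no $L(a)$ is an integer.
\end{itemize}

\begin{theorem}\label{thm:main}
Fix $i$. For general $a$, the spaces $\HH^i(a)$ have a constant dimension $N$.
They have bases in which each of the maps $F$ and $g^v$ is given, for general
$a$, by the value at $a$ of a matrix in $\mathrm{GL}_N(\mathcal{M})$.
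\end{theorem}

There is no hypothesis on $p$, and $X$ need not be smooth or liftable.
Theorem~\ref{thm:precise} is a finer version with complexes. It has no poles
and covers every $a$.

The bases in Theorem~\ref{thm:main} come from log crystalline cohomology. When
the data come from characteristic zero, Dwork's formulation asks for the
algebraic de~Rham bases. We obtain this for exponential sums at all primes of
good reduction, in the sense of Paragraph~\ref{sit:good}. We make no claim about
algebraic bases at the other primes.

\begin{theorem}\label{thm:algebraic}
Let $X$ be a smooth quasi-projective variety over a number field, with a regular
function $f$ and units $g_1,\dots,g_r$. For all but finitely many primes
$\mathfrak p$ the following holds in every degree $i$. Let $K$ be the completion
at $\mathfrak p$ with $\pi$ adjoined, and form $\HH^i(a)$ for the reduction of $X$
and $E=f^*\mathcal L_\pi$. Let $\omega(s)$ be any basis of the
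$K(s_1,\dots,s_r)$-vector space
\[
 \HH^i_{\mathrm{DR}}(X_{K(s)},\nabla_s),\qquad
 \nabla_s=\mathrm{d}+\pi\,\mathrm{d}f+\textstyle\sum_j s_j\dlog g_j .
\]
Then there are a nonzero polynomial $\delta$ and a matrix $G$ over $\cA$ such that,
for general $a$, $\omega(a)$ and $\omega(qa)$ are bases of $\HH^i(a)$ and
$\HH^i(qa)$ in which $F$ has the matrix $G(a)/\delta(a)$.
\end{theorem}

Our construction has two arithmetic consequences. The first says that every
exponential sum has a gamma function, if matrix values are allowed. No
character is excluded.

\begin{theorem}\label{thm:gk}
For any $(X,g,E)$ over $k$ there are locally analytic functions
$\Gamma_\pm\colon\Z_p^r\to\mathrm{M}_{N_\pm}(K)$ such that, for all $m\geq1$ and
all $a\in\Xi_m$,
\begin{multline*}
 \sum_{x\in X(k_m)}\chi_a(g(x))\Tr(F^m\mid E_x)\\
 =\Tr\bigl(\Gamma_+(a^{(0)})\cdots\Gamma_+(a^{(m-1)})\bigr)
 -\Tr\bigl(\Gamma_-(a^{(0)})\cdots\Gamma_-(a^{(m-1)})\bigr).
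\end{multline*}
\end{theorem}

The second is a statistical substitute for Stickelberger's theorem. Slopes of a
$q^m$-Frobenius are normalized so that $q^m$ has valuation $1$.

\begin{theorem}\label{thm:slopes}
In the situation of Theorem~\ref{thm:main} there are real numbers
$\lambda_1\le\dots\le\lambda_N$ with the following property. For each
$\epsilon>0$, the proportion of $a\in\Xi_m$ such that $\HH^i(a)$ has dimension
$N$ and its $l$-th slope is within $\epsilon$ of $\lambda_l$ for all $l$ tends to
$1$ as $m\to\infty$.
\end{theorem}

\begin{example}[Kummer towers]
Let $X_m\to X$ be the cover $y_j^{q^m-1}=g_j$, and let $E$ be trivial. Then
$\HH^i_{\mathrm{rig}}(X_m/K)=\bigoplus_{a\in\Xi_m}\HH^i(a)$, and the summands have
bounded dimension by Theorem~\ref{thm:precise}. Hence the counting measure of the
slopes of $\HH^i_{\mathrm{rig}}(X_m/K)$, divided by $q^{mr}$, converges to the
sum of the Dirac masses at the $\lambda_l$.

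For the Fermat curves $N=1$, and Stickelberger's theorem gives $\lambda_1=1/2$.
For the curves $y^{q^m-1}=g(x)$, with $g$ any squarefree polynomial of degree
$d\geq2$, we find that the slopes concentrate at no more than $d-1$ real numbers.
\end{example}

\begin{situation}
\textbf{Earlier results.}

(a) \textit{Dependence on the character.}
The principle is known for the gamma function \cite{Bo} and for hypergeometric
functions \cite{Dw1}, \cite[4.7.1]{Dw2}. See \cite{BC,Ke4} for later accounts of
these Frobenius matrices. Loeser \cite{Lo} studied the principle by means of
$D$-modules. Dwork's results give explicit domains of meromorphy, which we do
not try to optimize. We know of no earlier result of this kind for arbitrary
varieties, coefficients and degrees.

(b) \textit{Comparison with de~Rham cohomology.}
For the trivial character, Li and Zhang \cite{LZ} identify exponentially twisted
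de~Rham cohomology with rigid cohomology at almost all primes. Building on work
of Robba, they show that the twist by $\mathrm{e}^{\pi f}$ shrinks the radii of
convergence near $f=\infty$ and so kills the cohomology there. They conclude by
Mayer--Vietoris. Lemma~\ref{lem:acyclic} and Proposition~\ref{prop:comparison}
carry out their strategy uniformly in the exponent.
\end{situation}

\begin{situation}
\textbf{About the proof.}
The connection of $g^s$ is in general not convergent when $s$ lies outside
$\Z_p^r$. So it does not give a family of isocrystals over a polydisc. It does give
a family of log \emph{crystals}, because divided powers absorb the denominators of
$\binom{s}{\nu}$. On a proper log smooth scheme the cohomology of this family is
a perfect complex, and Frobenius acts on it by functoriality. The lattice needed
to recover $\HH^i(a)$ depends on the archimedean position of $a$. For
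Theorem~\ref{thm:gk} we encode that position by carries in base $q$, which are
locally constant $p$-adically.

Section~\ref{sec:crystal} constructs the family, and Section~\ref{sec:general}
descends it to an arbitrary variety. Section~\ref{sec:algebraic} treats algebraic
bases. The last two sections prove Theorems~\ref{thm:gk} and~\ref{thm:slopes}.
\end{situation}

\section{The Kummer crystal}\label{sec:crystal}

This section deals with the complement of a normal crossing divisor.

\begin{situation}
\textbf{Notation.}
\begin{itemize}
\item A \emph{pair} $(Y,D)$ is a smooth projective $k$-scheme $Y$ with a strict
normal crossing divisor $D=\sum D_j$. We put $U=Y\smallsetminus D$ and give $Y$ the
log structure $M_Y$ defined by $D$. Our reference for log crystalline cohomology
over $W=W(k)$ is \cite[\S\S5--6]{Ka}.
\item For units $g_1,\dots,g_r$ on $U$, put
$L_j(s)=\sum_i s_i\operatorname{ord}_{D_j}(g_i)$ and $\dv g^a=\sum_j L_j(a)D_j$.
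An integral divisor $Z=\sum z_jD_j$ is \emph{adapted to $a$} if no $L_j(a)-z_j$ is
a positive integer.
\item Let $\Lambda=\prod_bW\langle(s-b)/p\rangle$, where $b$ runs over
$\{0,\dots,p-1\}^r$. Then $\Lambda_K=\Lambda\otimes_WK$ is a finite product of
Tate algebras and a subring of $\cA$. For a complex $P$ over $\Lambda_K$, we write
$P(qs)$, $P(s+v)$ and $P(a)$ for its derived base changes along $s\mapsto qs$,
$s\mapsto s+v$ and $s\mapsto a$.
\end{itemize}
\end{situation}

\begin{situation}\label{sit:quoted}
We use three published theorems.

(a) \textit{Semistable reduction} (Kedlaya \cite[Theorem~2.4.4]{Ke3},
\cite[Theorem~6.4.5]{Ke2}). Let $E$ be an overconvergent $F$-isocrystal on a smooth
dense open $X$ of a proper variety $\overline X$. There are a pair $(Y,D)$ and an
alteration $Y\to\overline X$, with $U$ the preimage of $X$, such that $E|_U$ extends
to a locally free convergent log isocrystal on $Y$ with nilpotent residues.
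Restriction to $U$ is fully faithful on such log isocrystals. In particular the
Frobenius structure extends. We then call $E$ \emph{semistable} on $Y$.

(b) \textit{Convergent and crystalline cohomology} (Shiho
\cite[Theorem~3.1.1]{Sh}). A locally free convergent log isocrystal on a pair
defines a log crystal of finite presentation up to isogeny. The two have the same
cohomology after inverting $p$.

(c) \textit{Logarithmic and rigid cohomology} (Caro--Tsuzuki
\cite[Theorem~1.1.1]{CT}). Take a smooth formal $\cO_K$-scheme with a relative
strict normal crossing divisor $D$, an open subset $V$ of its special fiber, and a
locally free overconvergent log isocrystal on $V$. Suppose that the exponents are
rational and that none is a positive integer. Then its logarithmic overconvergent
de~Rham cohomology on $V$ maps isomorphically to its overconvergent de~Rham
cohomology on $V\smallsetminus D$.

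For a pair, the map from log convergent cohomology of $Y$ to rigid cohomology of
$U$ is constructed in \cite[\S2.4]{Sh}. Whether it is an isomorphism can be checked
Zariski locally on $Y$, where $(Y,D)$ lifts. So (c) applies to it.
\end{situation}

\begin{situation}\label{sit:construction}
\textbf{Construction.}
Let $T$ be an object of the log crystalline site of $Y$ over $W/p^n$, with divided
power ideal $J$. For a local section $x$ of $J$, set
\[
 (1+x)^{s_i}=\sum_{\nu\ge0}s_i(s_i-1)\cdots(s_i-\nu+1)\,x^{[\nu]}
 \in\cO_T\otimes_W\Lambda .
\]
The sum is finite, since a product of $p$ consecutive factors lies in $p\Lambda$.
The expression is multiplicative in $1+x$ and turns sums of exponents into
products. Indeed these are identities of divided power series with polynomial
coefficients, and they can be checked over $\Q$.

Each $g_i$ is a section of $M_Y^{\mathrm{gp}}$. Its local lifts $\tilde g_i$ to
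$M_T^{\mathrm{gp}}$ form a torsor under $1+J$. Let $\cK^s_T$ be the invertible
$\cO_T\otimes\Lambda$-module with local generators $\tilde g^s$ and relations
\[
 (w\tilde g)^s=\prod_iw_i^{s_i}\cdot\tilde g^s,\qquad w\in(1+J)^r.
\]
This commutes with pullback in $T$, so $\cK^s$ is a crystal. It is functorial in
$(Y,D,g)$. On a lift of the pair its connection is
$\mathrm{d}+\sum s_i\dlog\tilde g_i$. In the same way, the lifts to
$M_T^{\mathrm{gp}}$ of the local generators of $\cO_Y(Z)$ form an
$\cO_T^\times$-torsor, and define a crystal $\cO(Z)$. There is a map
$\cO(Z)\to\cO(Z')$ for $Z\leq Z'$. The definitions give
\begin{equation}\label{eq:rules}
 F^*(\cK^s(Z))=\cK^{qs}(qZ),\qquad \cK^{s+v}(Z+\dv g^v)=\cK^s(Z).
\end{equation}

Let $E$ be semistable on $Y$. Regard it as an isocrystal over $W[1/p]$ with an
action of $K$. Choose a crystal $\cE$ as in (\ref{sit:quoted}b), stable under
$\cO_K$. After dividing by its torsion, we may assume that its values on local
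lifts of the pair have no $p$-torsion. Define
\[
 P_Z=\Bigl(R\varprojlim_n
 R\Gamma_{\mathrm{crys}}\bigl(Y/(W/p^n),\ \cE\otimes\cK^s(Z)\bigr)\Bigr)[1/p].
\]
\end{situation}

\begin{proposition}\label{prop:perfect}
$P_Z$ is a perfect complex over $\Lambda_K$. If $Z$ is adapted to
$a\in\Z_{(p)}^r$, then $P_Z(a)\cong R\Gamma_{\mathrm{rig}}(U/K,E\otimes\cK^a)$.
\end{proposition}

\begin{proof}
Choose a finite affine cover of $Y$, with lifts of the pair and of $g$ on each
member. Before $p$ is inverted, the cohomology is computed by the alternating
\v{C}ech--de~Rham complex $C$ of the log divided power envelopes. This complex is
bounded. Its terms have the form $C_0\widehat\otimes_W\Lambda$, with $C_0$ a
complete flat $\cO_K$-module.

Let $\varpi$ be a uniformizer of $K$. Then $C/\varpi$ computes the log de~Rham
cohomology of a coherent sheaf with connection on $Y\otimes_k\Lambda/p$, relative
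to $\Lambda/p$. Since $Y$ is proper, this cohomology is finite over the regular
ring $\Lambda/p$. So $C/\varpi$ is perfect. As $C$ is complete, it is perfect over
$\Lambda\otimes_W\cO_K$.

On the factor of $\Lambda$ containing $a$, the elements $(s_i-a_i)/p$ form a regular
sequence on each term of $C$. Thus $P_Z(a)$ is the rational crystalline cohomology
of $\cE\otimes\cK^a(Z)$. Since $a_i\in\Z_p$, the series $(1+x)^{a_i}$ converges on
the whole open unit disc. Hence this crystal comes from a locally free convergent
log isocrystal extending $E\otimes\cK^a$. Its only exponent along $D_j$ is
$L_j(a)-z_j$. Now apply (\ref{sit:quoted}b) and (\ref{sit:quoted}c).
\end{proof}

By \eqref{eq:rules}, Frobenius induces a map $P_Z\to P_{Z'}(qs)$ whenever
$qZ\le Z'$. The next proof is the usual argument that Frobenius is an isogeny.

\begin{proposition}\label{prop:frobenius}
If $Z'=qZ+\sum t_jD_j$ with $0\le t_j<q$, then $P_Z\to P_{Z'}(qs)$ is an
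isomorphism in the derived category.
\end{proposition}

\begin{proof}
Put $\mathcal F=\cE\otimes\cK^s(Z)$. The crystals $F^*\cE$ and $\cE$ are isogenous.
So it suffices to show that the cone of
$R\Gamma(\mathcal F)\to R\Gamma((F^*\mathcal F)(\sum t_jD_j))$ has cohomology killed
by a power of $p$. This is local on $Y$.

Take an affine lift with \'etale coordinates $y_1,\dots,y_n$, each of which is
either a unit or the equation of a component of $D$. Put $t_j=0$ in the first case.
Lift $F$ by $y_j\mapsto y_j^q$. If $M$ is the value of $\mathcal F$ on the lift, the
source is the Koszul complex of the operators $\theta_j=\nabla(y_j\partial_j)$ on
$M$. The target is a Koszul complex on
\[
 \bigoplus_{-t_j\le\nu_j<q-t_j}y^\nu\otimes M,
\]
where the operators act on $y^\nu\otimes M$ as $\nu_j+q\theta_j$. The source maps to
the summand $\nu=0$, by multiplication by $q^d$ in degree $d$. If $\nu_j\ne0$, then
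$q/\nu_j\in p\Z_p$. So $\nu_j+q\theta_j$ is $\nu_j$ times an automorphism of $M$, and
$q$ kills the cohomology of that summand.
\end{proof}

\section{Rigid cohomology of an arbitrary variety}\label{sec:general}

\begin{situation}
Let $(X,g,E)$ be as in the introduction, and fix $n_0\ge0$. By de~Jong's theorem
\cite[Theorem~4.1]{dJ1} and (\ref{sit:quoted}a), there is a simplicial pair
$(Y_\bullet,D_\bullet)$ over a compactification of $X$ such that $U_\bullet\to X$ is
a proper hypercovering and $E$ is semistable on $Y_0$. By pullback, $E$ is
semistable on every $Y_n$. We keep only the levels $n\le n_0+1$ and the face maps.

A \emph{system} $Z=(Z_n)$ consists of integral divisors $Z_n$ supported on $D_n$,
with $\alpha^*Z_{n-1}\le Z_n$ for every face map $\alpha$. It is adapted to $a$ if
each $Z_n$ is.
\end{situation}

\begin{theorem}\label{thm:precise}
To each system $Z$ is attached a perfect complex $P_Z$ over $\Lambda_K$, with the
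following properties.
\begin{enumerate}
\item If $Z$ is adapted to $a\in\Z_{(p)}^r$, then $\HH^i(P_Z(a))\cong\HH^i(a)$ for
$i\le n_0$.
\item There are $\Lambda_K$-linear maps
\begin{gather*}
 P_Z\to P_{Z'}\quad(Z\le Z'),\qquad P_Z\to P_{Z'}(qs)\quad(qZ\le Z'),\\
 P_{Z+\dv g^v}(s+v)\xrightarrow{\sim}P_Z .
\end{gather*}
Where {\rm(1)} applies to source and target, they induce the identity, $F$ and $g^v$
respectively. The second is an isomorphism if $Z'=qZ$.
\item For every $a\in\Z_{(p)}^r$, the divisors $\lfloor\dv g^a\rfloor$ form a system
adapted to $a$, and $q\lfloor\dv g^a\rfloor\le\lfloor\dv g^{qa}\rfloor$. Only
finitely many systems arise from $a\in[0,1)^r$.
\end{enumerate}
In particular $\dim\HH^i(a)$ is bounded independently of $a$.
\end{theorem}

\begin{proof}
By full faithfulness in (\ref{sit:quoted}a), the extensions of $E$ to the $Y_n$ are
compatible with the face maps. Rescale the crystals $\cE_n$ by powers of $p$,
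successively in $n$, so that the maps $\alpha^*\cE_{n-1}\to\cE_n$ are integral. Then
the $\cE_n\otimes\cK^s(Z_n)$ form a sheaf on the crystalline site of the finite
diagram $Y_\bullet$. Define $P_Z$ to be its cohomology, completed and with $p$
inverted as in Paragraph~\ref{sit:construction}. It is a finite extension of shifts
of the complexes attached to the $Y_n$, so it is perfect. The maps in (2) come from
\eqref{eq:rules}. The last assertion of (2) follows from
Proposition~\ref{prop:frobenius}.

For (1) we need the comparison maps on the whole diagram. Choose an affine cover of
each $Y_n$, with lifts of the pair and of Frobenius. At level $n$, take the common
refinement of this cover and of the pullbacks of the lower covers under all
composites of face maps. Embed it in the product of the corresponding lifts. The
\v{C}ech nerves give an embedding system for $Y_\bullet$ with a Frobenius lift. The
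log convergent, log crystalline and rigid complexes are de~Rham complexes on this
system. The comparison maps are restrictions from the log tubes, so they commute
with faces, Frobenius and contiguity. They are quasi-isomorphisms on each level, by
the proof of Proposition~\ref{prop:perfect}. Therefore $P_Z(a)$ computes the rigid
cohomology of the truncation of $U_\bullet$.

Rigid cohomology with coefficients in an overconvergent isocrystal satisfies descent
for proper hypercoverings \cite{Ts}. The truncation does not affect the degrees
$i\le n_0$. This proves (1) and the rest of (2).

Finally, $\alpha^*\lfloor\dv g^a\rfloor$ is an integral divisor which is at most
$\dv(\alpha^*g)^a$. So it is at most $\lfloor\dv(\alpha^*g)^a\rfloor$. The remaining
assertions are immediate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $n_0=i$. Let $H_Z$ be the tensor product of $\HH^i(P_Z)$ with the total ring of
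fractions of $\Lambda_K$. By generic freeness, the cohomology of $P_Z$ is locally free
and commutes with specialization away from the zeros of a non-zero-divisor.

For $v\in\Z^r$, the families $0$, $-\dv g^v$ and $Z=\min(0,-\dv g^v)$ are systems.
Their coefficients vanish on the components with $L_j=0$, so all three are adapted to
general $a$. Consider
\[
 H_0(s+v)\cong H_{-\dv g^v}\longleftarrow H_Z\longrightarrow H_0 .
\]
Both arrows are isomorphisms at general $a$, by Theorem~\ref{thm:precise}. Such points
are dense in $\Z_p^r$, so both arrows are isomorphisms. Translations permute the
factors of $\Lambda_K$ transitively. Hence $H_0$ is free, of some rank $N$.

A basis of $H_0$ specializes to a basis of $\HH^i(a)$ for general $a$. The required
matrices are those of $H_0\cong H_0(qs)$ and $H_0(s+v)\cong H_0$.
\end{proof}

\section{Algebraic bases}\label{sec:algebraic}

In this section Gothic letters denote $\cO_K$-schemes, and the corresponding Roman
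letters denote their generic fibers.

\begin{situation}\label{sit:good}
\textbf{Good reduction.}
Let $\overline{\mathfrak X}$ be smooth and projective over $\cO_K$. Let
$\mathfrak D=\sum\mathfrak D_j$ be a relative strict normal crossing divisor with
complement $\mathfrak X$, and let the $g_i$ be units on $\mathfrak X$. Let
$f\colon\overline{\mathfrak X}\to\mathbf P^1$ be a morphism with polar divisor
$\mathfrak P=\sum m_j\mathfrak D_j$, where each $m_j$ is zero or prime to $p$.

By resolution of singularities and spreading out, the data of
Theorem~\ref{thm:algebraic} have such a model at almost all primes. We prove the
conclusion of that theorem whenever such a model exists.
\end{situation}

\begin{situation}\label{sit:Q}
Let $\cC$ be the complex $\Omega^\bullet_{\overline X}(\log D)(*P)[s]$ with
differential $\nabla_s$, and put $Q=R\Gamma(\overline X,\cC)$. We recall two standard
facts.

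(a) The modules $\HH^i(Q)$ are finite over $K[s]$. Indeed, filter $\cC$ by the
subcomplexes $\Omega^\bullet(\log D)((\bullet+l)P)[s]$, $l\ge0$, as in \cite{Yu}. The
successive quotients are Koszul complexes of $\pi\dlog f$. They are exact, since this
logarithmic form vanishes nowhere on $P$.

(b) $Q\otimes K(s)$ computes $\HH^\bullet_{\mathrm{DR}}(X_{K(s)},\nabla_s)$. If no
$L_j(a)$ is a positive integer, then $Q(a)$ computes
$\HH^\bullet_{\mathrm{DR}}(X,\nabla_a)$. This is the comparison of logarithmic and
meromorphic complexes \cite[II.3.13--3.14]{De} on $\overline X\smallsetminus P$.
\end{situation}

Let $\mathbf B_h$ be the union of the closed rigid polydiscs of radius $p^{-h}$
centered at points of $\Z_p^r$. Then $\cA=\varinjlim\cO(\mathbf B_h)$. By Amice
\cite{Am}, $\lfloor\nu/p^h\rfloor!\binom{s_i}{\nu}$ has norm $1$ on $\mathbf B_h$.
Hence
\begin{equation}\label{eq:amice}
 \Bigl|\binom{s_i}{\nu}\Bigr|\le\eta_h^{\nu}\ \text{ on }\mathbf B_h,
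 \qquad\eta_h=p^{1/p^h}.
\end{equation}
For $\rho\in p^{\Q}$ with $\rho>1$, let $V_\rho$, $T_\rho$ and $S_\rho$ be the subspaces
of $\overline X^{\mathrm{an}}$ on which $|f|\le\rho$, $|f|\ge\rho$ and $|f|=\rho$
respectively. The space $T_\rho$ contains $P$.

\begin{lemma}\label{lem:acyclic}
If $\eta_h<\rho$, then $\cC$ has zero hypercohomology on $T_\rho\times\mathbf B_h$ and on
$S_\rho\times\mathbf B_h$. The same holds with a point $a\in\Z_p^r$ in place of
$\mathbf B_h$.
\end{lemma}

\begin{proof}
Both spaces specialize into the special fiber of $\mathfrak P$. By a \v{C}ech argument,
we may work on the generic fiber of the completion of a small affine open
$\operatorname{Spec}B$ around a point of that fiber. There $\tau=1/f$ is a unit times
$\prod y_j^{m_j}$, for \'etale coordinates $y_j$ adapted to $\mathfrak D$, with
$p\nmid m_1$.

The de~Rham complex is a direct summand of that of any finite \'etale cover. So we may
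extract an $m_1$-th root of the unit and assume $\tau=\prod y_j^{m_j}$. Put
\[
 \theta=-m_1^{-1}y_1\partial_1,\qquad
 \Theta=\theta+\sum_is_i\,\theta(g_i)/g_i,\qquad\partial=\tau\Theta .
\]
Then $\theta f=f$, and the Lie derivative along $\theta$ kills the coordinate basis of
logarithmic forms. Cartan's formula gives, on coefficients in that basis,
\[
 \nabla_s\iota_\theta+\iota_\theta\nabla_s=\Theta+\pi f=f(\partial+\pi).
\]
A complex with a null-homotopic automorphism is acyclic. So it suffices to prove that
$\partial+\pi$ is bijective on functions.

By \'etaleness there is a homomorphism $e\colon B\to B[[t]]$, congruent to the identity
modulo $t$, with $e(y_1)=y_1(1+t)^{-1/m_1}$ and $e(y_j)=y_j$ for $j>1$. We have
\[
 \sum_{\nu\ge0}\binom{\Theta}{\nu}t^\nu=\prod_i\bigl(e(g_i)/g_i\bigr)^{s_i}\cdot e .
\]
For integral $s$ this is Taylor's formula, and the coefficients of both sides are
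polynomial in $s$. Each $g_i$ is a unit times a monomial, so $e(g_i)/g_i\in1+tB[[t]]$.
By \eqref{eq:amice}, $\binom\Theta\nu$ therefore has norm at most $\eta_h^\nu$ on
$R=\widehat B_K\widehat\otimes\cO(\mathbf B_h)$.

Let $R'$ be the algebra of the affinoid $|\tau|\le\rho^{-1}$, or of $|\tau|=\rho^{-1}$,
in $\operatorname{Sp}R$. Its elements are series $\sum c_l\tau^l$ with $c_l\in R$. Give
it the quotient norm induced by $\max|c_l|\rho^{-l}$. We have
$\binom\Theta\nu(c\tau^l)=\tau^l\binom{\Theta-l}\nu c$, and $\binom{\Theta-l}\nu$ is an
integral combination of the $\binom\Theta{\nu'}$ with $\nu'\le\nu$. So the same bound
holds on $R'$. Now $\partial^\nu=\nu!\,\tau^\nu\binom\Theta\nu$, and
$|\nu!/\pi^\nu|\le p\nu$ for $\nu\geq1$. Therefore
\[
 \|(\partial/\pi)^\nu\|\le p\nu\,(\eta_h/\rho)^\nu\longrightarrow0,
\]
and a geometric series inverts $\partial+\pi$ on $R'$.

On $T_\rho$ we must also allow poles along $P$. The operator $\partial$ is locally
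nilpotent on $R'[f]/R'$, so $\partial+\pi$ is bijective on $R'[f]$ too. The proof at a
point $a$ is the same, with $1$ in place of $\eta_h$.
\end{proof}

\begin{proposition}\label{prop:comparison}
The natural map
\[
 \HH^i(Q)\otimes_{K[s]}\cA\to
 \varinjlim_{\rho\to1,\ h\to\infty}\HH^i(V_\rho\times\mathbf B_h,\cC)
\]
is an isomorphism. If $a\in\Z_{(p)}^r$ and no $L_j(a)$ is a positive integer, then
$\HH^i_{\mathrm{DR}}(X,\nabla_a)\to\HH^i(a)$ is an isomorphism.
\end{proposition}

\begin{proof}
By GAGA and the flatness of $\cO(\mathbf B_h)$ over $K[s]$, the hypercohomology of $\cC$
on $\overline X^{\mathrm{an}}\times\mathbf B_h$ is $\HH^i(Q)\otimes\cO(\mathbf B_h)$. The
spaces $V_\rho$ and $T_\rho$ form an admissible cover with intersection $S_\rho$. By
Lemma~\ref{lem:acyclic} and Mayer--Vietoris, restriction to $V_\rho\times\mathbf B_h$ is
an isomorphism when $\eta_h<\rho$. These pairs $(\rho,h)$ are cofinal, which proves the
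first assertion.

The same argument at $a$ identifies $\HH^i(Q(a))$ with the logarithmic overconvergent
cohomology of the special fiber of $\overline{\mathfrak X}\smallsetminus\mathfrak P$. The
second assertion follows from (\ref{sit:Q}b) and (\ref{sit:quoted}c).
\end{proof}

\begin{proposition}\label{prop:lift}
There is an $\cA$-linear map $\Phi\colon\HH^i(Q)\otimes\cA\to\HH^i(Q(qs))\otimes\cA$
which is compatible with $F\colon\HH^i(a)\to\HH^i(qa)$ under evaluation at every
$a\in\Z_{(p)}^r$.
\end{proposition}

\begin{proof}
We use Jouanolou's trick to get a global Frobenius lift. Embed $\overline{\mathfrak X}$
in $\mathbf P^d$. The affine scheme of idempotent matrices $(x_{jl})$ of rank one is an
affine space bundle over $\mathbf P^d$. Its pullback $\mathfrak Y$ to
$f^{-1}(\mathbf A^1)$ is affine, and its ring $B$ is generated by $f$ and the $x_{jl}$.

The affinoid $Y_\rho=\{|f|\le\rho,\ |x_{jl}|\le\rho\}$ is a bundle of polydiscs of
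radius $\rho$ over $V_\rho$. It is trivial over a finite cover independent of $\rho$.
Integration along the fibers converges after any decrease of $\rho$. So pullback to
$Y_\rho$ does not change the colimit in Proposition~\ref{prop:comparison}. Thus
$\HH^i(Q)\otimes\cA$ is the cohomology of the logarithmic de~Rham complex of $\nabla_s$
over the ring $\varinjlim\cO(Y_\rho\times\mathbf B_h)$. Replacing $g$ by $g^q$ gives the
same statement for $Q(qs)$ and $\nabla_{qs}$.

The pullbacks of the $\mathfrak D_j$ define a smooth morphism from $\mathfrak Y$ to a
power of the stack $[\mathbf A^1/\mathbf G_{\mathrm m}]$. The divisors $q\mathfrak D_j$
define a second morphism to that stack. The base change of the first along the second is
a smooth affine $\mathfrak Y$-scheme, and Frobenius gives it a section modulo $\varpi$.
This section lifts over the weak completion $B^\dagger$, which is henselian along
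$\varpi$ (cf.\ \cite[\S2.4]{vdP}). We obtain a Frobenius lift $\varphi$ of $B^\dagger$
with $\varphi^*\mathfrak D_j=q\mathfrak D_j$.

It follows that $\varphi$ acts on logarithmic forms and that
$u_i=\varphi(g_i)/g_i^q$ lies in $1+\varpi B^\dagger$. For $\rho$ near $1$ we have
$|u_i-1|<1$ on $Y_\rho$. By \eqref{eq:amice}, the binomial series $u_i^{s_i}$ converges on
$Y_\rho\times\mathbf B_h$ for large $h$. The function $\exp\pi(\varphi(f)-f)$ is
overconvergent, being the Frobenius structure of $f^*\mathcal L_\pi$. So
\[
 \exp\bigl(\pi(\varphi(f)-f)\bigr)\prod_iu_i^{s_i}\cdot\varphi^*
\]
is an $\cA$-linear map from the complex of $\nabla_s$ to that of $\nabla_{qs}$. It defines
$\Phi$. At $s=a$, and away from $\mathfrak D$, it is the Monsky--Washnitzer Frobenius of
an affine space bundle over $\mathfrak X\otimes k$. That bundle has the same rigid
cohomology as $\mathfrak X\otimes k$.
\end{proof}

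\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
Multiply the basis by a polynomial. By (\ref{sit:Q}b), we may then assume that its members
$\omega_l$ lie in $\HH^i(Q)$. By (\ref{sit:Q}a) and generic freeness, there is a nonzero
polynomial $\delta_0$ with two properties: $\delta_0\HH^i(Q)\subset\sum K[s]\omega_l$, and
$\omega(a)$ is a basis of $\HH^i(Q(a))$ whenever $\delta_0(a)\ne0$. The first gives
\[
 \delta_0(qs)\,\Phi(\omega_l)=\sum_jG_{jl}\,\omega_j(qs),\qquad G_{jl}\in\cA .
\]
Evaluate at a general $a$, and apply Propositions~\ref{prop:comparison}
and~\ref{prop:lift}.
\end{proof}

\section{The Gross--Koblitz formula}

We return to varieties over $k$. For $b\in\Z_p^r$, let $\mu(b)\in\{0,\dots,q-1\}^r$ be
congruent to $-b$ modulo $q$, and put
\[
 \sigma(b)=(b+\mu(b))/q .
\]
For $a\in\Xi_m$ we have $\sigma(a^{(j+1)})=a^{(j)}$.

\begin{situation}
\textbf{Carries.}
Let $L$ be an integral linear form. Let $c$ be $q$ times the sum of the absolute values
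of its coefficients. Given $b\in\Z_p^r$ and an integer $z\in[-c,c]$, define integers $z'$
and $t$ by
\begin{equation}\label{eq:carry}
 z+L(\mu(b))=qz'+t,\qquad0\le t<q .
\end{equation}
Then $z'\in[-c,c]$. We regard this as a step from $(b,z)$ to $(\sigma(b),z')$, with
\emph{remainder} $t$.
\end{situation}

\begin{lemma}\label{lem:carry}
Let $a\in\Xi_m$. There is exactly one $z$ such that $m$ steps lead from $(a,z)$ back to
$(a,z)$ with some remainder different from $q-1$. It is $z=\lfloor L(a)\rfloor$, and each
point of its path has the form $(b,\lfloor L(b)\rfloor)$.
\end{lemma}

\begin{proof}
A step replaces the rational number $x=L(b)-z$ by $(x+t)/q$. On a closed path, $x$ is
therefore the real number whose periodic expansion in base $q$ consists of the
remainders. So $x\in[0,1]$, and $x=1$ exactly when all remainders equal $q-1$. This proves
uniqueness.

Conversely, the steps preserve the condition $0\le x<1$. So the path starting at
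$(a,\lfloor L(a)\rfloor)$ has the stated form and closes up. Its remainders are not all
$q-1$, because $x<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gk}]
Write $S_X(m,a)$ for the sum in the theorem. Functions of $(m,a)$ of the required shape
are closed under sums and differences. We use induction on $\dim X$. So we may discard
subsets of lower dimension, and assume that $X$ is smooth, affine and integral, of
dimension $n$.

\emph{Step 1: reduction to a pair with a group action.}
Apply (\ref{sit:quoted}a), and then de~Jong's theorem on Galois alterations
\cite[Theorem~5.13]{dJ2}. We get a pair $(Y,D)$ with an action of a finite group $\Delta$,
and a dominant invariant morphism $U\to X$. The isocrystal $E$ is semistable on $Y$, and
$k(Y)^\Delta$ is purely inseparable over $k(X)$. Thus $U/\Delta\to X$ restricts to a
universal homeomorphism between dense open subsets. By induction it suffices to treat
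$S_{U/\Delta}$.

Let $F_a$ be the $q^m$-Frobenius on
$\HH^i_{\mathrm{rig}}(U/K,E^\vee\otimes\cK^a)$. The trace formula \cite{ELS} and Poincar\'e
duality \cite{Ke1} give $S_U(m,a)=\sum(-1)^i\Tr(q^{mn}F_a^{-1})$. Apply this formula to the
twists of $U\otimes k_m$ by the elements of $\Delta$. Above each $k_m$-point of $U/\Delta$,
these twists have $\#\Delta$ rational points in total. Averaging, we obtain
\begin{equation}\label{eq:trace}
 S_{U/\Delta}(m,a)=\sum_i(-1)^i
 \Tr\bigl(\varepsilon\,q^{mn}F_a^{-1}\mid\HH^i_{\mathrm{rig}}(U/K,E^\vee\otimes\cK^a)\bigr),
\end{equation}
where $\varepsilon$ is the projector onto the $\Delta$-invariants.

\emph{Step 2: the matrices.}
Let $J$ be the set of $\Delta$-orbits of components of $D$. The forms $L_j$ are constant on
orbits. For $z\in\Z^J$, let $P_z$ be the complex of Section~\ref{sec:crystal} for $E^\vee$
and the divisor with coefficients $z$. Represent it by a bounded complex of finite
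projective $\Lambda_K$-modules. By (\ref{sit:quoted}a), $\Delta$ acts on it up to homotopy,
compatibly with Frobenius and contiguity.

Let $z$ run over the finite set $\prod_j(\Z\cap[-c_j,c_j])$, where $c_j$ is the constant
attached to $L_j$. For $\mu\in\{0,\dots,q-1\}^r$, define $z'$ and $t$ by
$z_j+L_j(\mu)=qz_j'+t_j$, as in \eqref{eq:carry}. Proposition~\ref{prop:frobenius} and
\eqref{eq:rules} give an isomorphism
\[
 g^\mu F\colon P_{z'}\xrightarrow{\sim}P_{z+L(\mu)}(qs)\xrightarrow{\sim}P_z(qs-\mu).
\]
Choose a chain map representing $\varepsilon\,q^n(g^\mu F)^{-1}$. Taking $\mu=\mu(b)$ and
$s=\sigma(b)$, we get maps
\[
 V_z(b)\colon P_z(b)\to P_{z'}(\sigma(b)).
\]
Write each term of each $P_z$ as a summand of a free module, and extend these maps by zero
on the complements. They become matrices whose entries are locally analytic in $b$.

For $I\subset J$, define a square matrix $\Gamma_I(b)$ with blocks indexed by the $z$. Its
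$(z',z)$ block is $V_z(b)$ if $t_j=q-1$ for all $j\in I$. All its other blocks are zero. It
preserves the cohomological degree. Let $\operatorname{Str}$ denote the trace with signs
given by that degree.

\emph{Step 3: the trace.}
The number $\operatorname{Str}(\Gamma_I(a^{(1)})\cdots\Gamma_I(a^{(m)}))$ is a sum over the
closed paths of $m$ steps on which $t_j=q-1$ throughout, for all $j\in I$. By inclusion and
exclusion,
\[
 \sum_{I\subset J}(-1)^{\#I}
 \operatorname{Str}\bigl(\Gamma_I(a^{(1)})\cdots\Gamma_I(a^{(m)})\bigr)
\]
is the sum over the closed paths on which no $t_j$ is constantly $q-1$. By
Lemma~\ref{lem:carry} there is only one such path. Its divisor at each point $b$ is
$\lfloor\dv g^b\rfloor$, which is adapted to $b$.

The supertrace of a chain map can be computed on cohomology. So by
Proposition~\ref{prop:perfect}, this path contributes the right side of \eqref{eq:trace}.
Let $\Gamma_+$, respectively $\Gamma_-$, be the direct sum of the degree $i$ parts of the
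$\Gamma_I$ with $i+\#I$ even, respectively odd. Since $a^{(m)}=a^{(0)}$ and traces are
invariant under cyclic permutation, the theorem follows.
\end{proof}

\section{Slopes}

The map $\sigma$ is the shift on the base $q$ digits of $-b$. It preserves the Haar measure
on $\Z_p^r$ and is ergodic. Let $\Pi_m$ be the set of fixed points of $\sigma^m$. It has one
point in each class modulo $q^m$, and $\Xi_m$ is obtained from it by removing the points
with a coordinate equal to $1$. We say that \emph{most} $a\in\Pi_m$ have a property if the
proportion having it tends to $1$.

If $\delta\in\cA$ is a non-zero-divisor, then $\log|\delta|$ is integrable. Indeed, by
Weierstrass preparation, $\delta$ is locally a unit times a monic polynomial in a suitable
coordinate, and $\int_{\Z_p}\log|x-\xi|\,\mathrm dx$ is bounded below independently of $\xi$.

The next lemma is an analogue, for periodic orbits, of the law of large numbers for
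spectral radii in \cite{AS}. Its proof uses an ultrametric form of the avalanche principle
of Goldstein and Schlag \cite{GS}.

\begin{lemma}\label{lem:periodic}
Let $G\in\mathrm M_N(\cA)$, with $\det G$ a non-zero-divisor, and put
$G_n(b)=G(\sigma^{n-1}b)\cdots G(\sigma b)G(b)$. There are real numbers
$\kappa_0,\dots,\kappa_N$ such that, for most $a\in\Pi_m$ and all $l$, the spectral radius
of $\wedge^lG_m(a)$ is $\exp(m\kappa_l+o(m))$.
\end{lemma}

\begin{proof}
Scale $G$ so that its entries are integral. Let $\|\cdot\|$ be the largest absolute value of
an entry. By Kingman's subadditive ergodic theorem, $n^{-1}\log\|\wedge^lG_n\|$ converges
almost everywhere to a constant $\kappa_l$. We have
$0\ge\kappa_l\ge\kappa_N=\int\log|\det G|>-\infty$. The Smith normal form shows that
$l\mapsto\kappa_l$ is concave.

As $G$ is Lipschitz and integral, $a\equiv b\pmod{q^m}$ implies
\[
 \|\wedge^lG_n(a)-\wedge^lG_n(b)\|\le Cq^{n-m}\qquad(n\le m).
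\]
Fix an integer $d$ with $(d-2)\log q>2(1-\kappa_N)$. For $n=m/d+O(1)$ or $n=2m/d+O(1)$, this
error is less than $\exp(n(\kappa_N-1))$ when $m$ is large. For these $n$ it follows that
$\log\|\wedge^lG_n(a)\|=n\kappa_l+o(m)$ for most $a\in\Pi_m$.

Cut the product into $d$ blocks of nearly equal length, $G_m(a)=M_d\cdots M_1$. Since
$\sigma$ permutes $\Pi_m$, most $a$ satisfy
\begin{equation}\label{eq:blocks}
 \log\|\wedge^lM_j\|=\frac{m\kappa_l}d+o(m),\qquad
 \log\|\wedge^l(M_{j+1}M_j)\|=\frac{2m\kappa_l}d+o(m)
\end{equation}
for all $l$ and all $j$ modulo $d$. Let $\beta_l$ be the logarithm of the spectral radius of
$\wedge^lG_m(a)$. Then $\beta_l\le m\kappa_l+o(m)$, with equality for $l=0$ and $l=N$. The
function $l\mapsto\beta_l$ is concave. So it remains to prove the lower bound at the indices
with $\kappa_{l-1}+\kappa_{l+1}<2\kappa_l$.

For such an $l$, let $A_j$ be $\wedge^lM_j$ scaled to have norm $1$. Its second elementary
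divisor has absolute value
\[
 \|\wedge^{l-1}M_j\|\,\|\wedge^{l+1}M_j\|\big/\|\wedge^lM_j\|^2\le\exp(-cm),
\]
for a constant $c>0$. So $A_j$ is within $\exp(-cm)$ of a product $u_jw_j$ of a column and a
row, both of norm $1$. By \eqref{eq:blocks}, $\|A_{j+1}A_j\|=\exp(o(m))$. Hence
$|w_{j+1}u_j|=\exp(o(m))$. The trace of $A_d\cdots A_1$ is within $\exp(-cm)$ of
$\prod_jw_{j+1}u_j$, so its absolute value is $\exp(o(m))$. The spectral radius is at least
the absolute value of the trace. This gives $\beta_l\ge m\kappa_l+o(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slopes}]
By Theorem~\ref{thm:main}, the inverse of $g^{\mu(b)}F\colon\HH^i(\sigma b)\to\HH^i(b)$ has
the matrix $G(b)/\delta(b)$ for general $b$. Here $G\in\mathrm M_N(\cA)$, and $\delta$ and
$\det G$ are non-zero-divisors. After multiplying $G$ and $\delta$ by a common factor, we may
assume that this holds whenever $\delta(b)\ne0$ and $L(b)\notin\Z$, for finitely many nonzero
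forms $L$.

We claim that for most $a\in\Pi_m$ these conditions hold on the whole orbit of $a$. The
proportion of $b\in\Pi_m$ with $L(b)\in\Z$ is $O(q^{-m})$. If $\delta(b)=0$, then
$|\delta|\le Cq^{-m}$ on the class of $b$ modulo $q^m$. The set where $|\delta|\le Cq^{-m}$
has measure $o(1/m)$, because $\log|\delta|$ is integrable. An orbit has at most $m$ points,
so the claim follows.

Thus for most $a\in\Xi_m$ the space $\HH^i(a)$ has dimension $N$, and the inverse of its
$q^m$-Frobenius has the matrix $G_m(a)/\delta_m(a)$. Apply Lemma~\ref{lem:periodic} to $G$ and
to the $1\times1$ matrix $\delta$. The spectral radii of the exterior powers determine the
absolute values of all the eigenvalues, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Am} Y.~Amice, \emph{Interpolation $p$-adique}, Bull. Soc. Math. France 92 (1964).
\bibitem{AS} R.~Aoun and C.~Sert, \emph{Law of large numbers for the spectral radius of
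random matrix products}, Amer. J. Math. 143 (2021).
\bibitem{BC} F.~Baldassarri and M.~Cailotto, \emph{$p$-adic formulas and unit root
$F$-subcrystals of the hypergeometric system}, Riv. Mat. Univ. Parma (7) 3* (2004).
\bibitem{Bo} M.~Boyarsky, \emph{$p$-adic gamma functions and Dwork cohomology}, Trans. Amer.
Math. Soc. 257 (1980).
\bibitem{CT} D.~Caro and N.~Tsuzuki, \emph{Overholonomicity of overconvergent
$F$-isocrystals over smooth varieties}, Ann. of Math. 176 (2012).
\bibitem{dJ1} A.~J.~de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math.
IH\'ES 83 (1996).
\bibitem{dJ2} A.~J.~de~Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47
(1997).
\bibitem{De} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers
r\'eguliers}, Lecture Notes in Math. 163, 1970.
\bibitem{Dw1} B.~Dwork, \emph{On the Boyarsky principle}, Amer. J. Math. 105 (1983).
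\bibitem{Dw2} B.~Dwork, \emph{Generalized hypergeometric functions}, Clarendon Press, 1990.
\bibitem{ELS} J.-Y.~\'Etesse and B.~Le~Stum, \emph{Fonctions $L$ associ\'ees aux
$F$-isocristaux surconvergents I}, Math. Ann. 296 (1993).
\bibitem{GS} M.~Goldstein and W.~Schlag, \emph{H\"older continuity of the integrated density
of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic
functions}, Ann. of Math. 154 (2001).
\bibitem{GK} B.~Gross and N.~Koblitz, \emph{Gauss sums and the $p$-adic $\Gamma$-function},
Ann. of Math. 109 (1979).
\bibitem{Ka} K.~Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in: Algebraic
analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.
\bibitem{Ke1} K.~Kedlaya, \emph{Finiteness of rigid cohomology with coefficients}, Duke Math.
J. 134 (2006).
\bibitem{Ke2} K.~Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals I},
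Compos. Math. 143 (2007).
\bibitem{Ke3} K.~Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals IV},
Compos. Math. 147 (2011).
\bibitem{Ke4} K.~Kedlaya, \emph{Frobenius structures on hypergeometric equations},
arXiv:1912.13073.
\bibitem{LZ} S.~Li and D.~Zhang, \emph{Exponentially twisted de~Rham cohomology and rigid
cohomology}, arXiv:2111.05689.
\bibitem{Lo} F.~Loeser, \emph{Principe de Boyarsky et $D$-modules}, Math. Ann. 306 (1996).
\bibitem{vdP} M.~van~der~Put, \emph{The cohomology of Monsky and Washnitzer}, M\'em. Soc.
Math. France 23 (1986).
\bibitem{Sh} A.~Shiho, \emph{Crystalline fundamental groups II: log convergent cohomology and
rigid cohomology}, J. Math. Sci. Univ. Tokyo 9 (2002).
\bibitem{Ts} N.~Tsuzuki, \emph{Cohomological descent of rigid cohomology for proper
coverings}, Invent. Math. 151 (2003).
\bibitem{Yu} J.-D.~Yu, \emph{Irregular Hodge filtration on twisted de~Rham cohomology},
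Manuscripta Math. 144 (2014).
\end{thebibliography}
\end{document}
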